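\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1}\\}
\newcommand{\step}[1]{\noindent{\bf #1}\\}
\newcommand{\qeda}{\hfill$\square$\medskip}

\begin{document}

\title{\bf Almost everywhere regularity of the free boundary\\ for obstacle problems with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\small\bf Abstract}
\noindent{\small We consider the obstacle problem
$$\dv(A\nabla u)-\kappa u_t=f\chi_{\{u>0\}},\qquad u\ge0,\qquad u_t\ge0 .$$
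It contains the one-phase Stefan problem in a heterogeneous medium and, for $\kappa=0$, one-parameter families of classical obstacle problems. The coefficients are only bounded, uniformly positive and measurable. We prove that the time at which the free boundary reaches a point is differentiable almost everywhere, with non-zero gradient. At the corresponding free boundary points, $u$ has a second order expansion which satisfies the Stefan law. If $A$ and $f$ are continuous, with any modulus, or have small mean oscillation, then almost every free boundary is rectifiable and has locally finite $(n-1)$-dimensional measure. A planar example shows that the measure can be infinite for a whole interval of times when $f$ is merely measurable.}

\medskip
\noindent{\small{\bf AMS Classification:} 35R35, 35R05, 80A22.}\\
{\small{\bf Keywords:} Obstacle problem, Stefan problem, measurable coefficients, rectifiability, square function.}

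\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$ be open, $n\ge2$. This paper concerns continuous solutions of
\begin{equation}\label{eq}
\left\{\begin{array}{l}
Hu:=\dv(A(x)\nabla u)-\kappa(x)u_t=f(x)\chi_{\{u>0\}}\\[2pt]
u\ge0,\qquad u_t>0\ \text{ in }\{u>0\}
\end{array}\right.\qquad\text{in }\Omega\times(0,T).
\end{equation}
The coefficients are measurable, $A$ is symmetric, $\lambda I\le A\le\lambda^{-1}I$ and $\lambda\le f\le\lambda^{-1}$. Two cases are treated together:
\begin{itemize}
\item[(P)] $\lambda\le\kappa\le\lambda^{-1}$ and $u\in H^1_{\rm loc}(\Omega\times(0,T))$;
\item[(E)] $\kappa=0$, the equation holds in $H^1_{\rm loc}(\Omega)$ for each $t$, and $u$ is convex in $t$. Here $u_t$ is the left derivative.
\end{itemize}
Case (P) is the one-phase Stefan problem with conductivity $A$, heat capacity $\kappa$, latent heat $f$ and temperature $\theta=u_t$. Case (E) includes the classical obstacle problem with boundary data $g+t$. We define the \emph{melting time}, the swept region and the free boundary by
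$$\tau(x)=\inf\{t:u(x,t)>0\},\qquad D=\{0<\tau<T\},\qquad \Gamma_t=\Omega\cap\partial\{u(\cdot,t)>0\},$$
with $\tau(x)=T$ if $u(x,\cdot)\equiv0$. We will see that $D$ is open, $\tau$ is continuous in $D$ and $\Gamma_t=\{\tau=t\}$.

Lindgren and Monneau \cite{LM13,LM15} showed that the pointwise theory of the parabolic obstacle problem survives when $f$ satisfies a Dini condition at the point under study. A continuous function may satisfy such a condition nowhere. We ask what remains true when no modulus of continuity is given, for $f$ or for $A$.

\subsection{Main results}

The first result needs no further hypothesis.

\begin{thm}\label{thm:A}{\bf (Expansion at almost every free boundary point)}\\
Let $u$ solve \eqref{eq}. There is a set $D^*\subset D$ with $|D\setminus D^*|=0$ such that, at each $x_0\in D^*$, the function $\tau$ is differentiable and $p:=\nabla\tau(x_0)\ne0$. Moreover, with $a=f(x_0)/(A(x_0)p\cdot p)$,
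\begin{equation}\label{exp}
\frac{u(x_0+rx,\tau(x_0)+rt)}{r^2}\to\frac a2\big((t-p\cdot x)^+\big)^2,\qquad
\frac{\theta(x_0+rx,\tau(x_0)+rt)}{r}\to a\,(t-p\cdot x)^+
\end{equation}
locally uniformly as $r\to0$. Each set $\Gamma_t\cap D^*$ is $(n-1)$-rectifiable, and in $D\times(0,T)$
\begin{equation}\label{flux}
H\theta=\frac{f}{|\nabla\tau|}\;d\HH^{n-1}|_{\Gamma_t\cap D^*}\,dt .
\end{equation}
\end{thm}

The second limit in \eqref{exp} satisfies the Stefan law $f\theta_t=A\nabla\theta\cdot\nabla\theta$. Thus, in an arbitrary medium, almost every particle melts at a point where the interface has a tangent plane and a finite, non-zero velocity.

To describe the whole free boundary we use the mean oscillation
$$\omega(x,r)=\frac1{|B_r|}\int_{B_r(x)}|A-A_{B_r(x)}|+|f-f_{B_r(x)}| ,$$
where subscripts denote averages.

\begin{thm}\label{thm:B}{\bf (Almost every free boundary is rectifiable)}\\
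There are $\e_0>0$ and $p>1$, depending only on $n$ and $\lambda$, with the following property. Let $u$ solve \eqref{eq}, and suppose that $\limsup_{r\to0}\sup_{x\in U}\omega(x,r)<\e_0$ for all $U\Subset\Omega$. Then $\tau\in W^{1,p}_{\rm loc}(D)$. For almost every $t$, the set $\Gamma_t$ is $(n-1)$-rectifiable, it has locally finite $\HH^{n-1}$ measure, and \eqref{exp} holds at $\HH^{n-1}$-almost all of its points.
\end{thm}

The hypothesis holds if $A$ and $f$ are continuous, or belong to VMO, or are small bounded perturbations of such functions. It cannot be dropped.

\begin{thm}\label{thm:C}{\bf (Free boundaries of infinite length)}\\
In case {\rm(E)}, with $n=2$ and $A=I$, there are a measurable $f$, bounded between positive constants, and a solution of \eqref{eq} such that $\Gamma_t$ has infinite length in a fixed compact set for every $t\in[1,2]$.
\end{thm}

\begin{rem}
In this example $\tau\notin BV_{\rm loc}$. So Theorem \ref{thm:A} cannot be deduced from a Sobolev estimate for $\tau$.
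\end{rem}

\subsection{Known results}

For smooth coefficients, the theory goes back to Caffarelli \cite{Caf77,Caf98}. Regularity for almost every $t$ is proved in low dimensions in \cite{FRS20,FRS24,Col}. Mart\'inez and Ros-Oton \cite{MR} recently obtained the sharp dimension of the parabolic singular set for Lipschitz $f$. The classical bounds on the measure of the free boundary \cite{BK,Caf81} come from differentiating the equation.

Under Dini conditions, the free boundary has tangent planes at regular points. This is due to Blank \cite{Bl} and Monneau \cite{Mon} in the elliptic case, and to Lindgren and Monneau \cite{LM13,LM15} in the parabolic case. Blank also showed that, without such a condition, the free boundary can spiral around a regular point. Blank and Hao \cite{BH1,BH2} proved quadratic growth and non-degeneracy for measurable coefficients, and Reifenberg flatness at regular points for VMO coefficients. Reifenberg flatness implies neither tangent planes nor finite measure. To our knowledge, Theorems \ref{thm:A} and \ref{thm:B} are new even for $A=I$ and continuous $f$. Formula \eqref{flux} may be compared with the fact that, in a fixed ball, the elliptic measure can be singular even for continuous $A$ \cite{CFK}.

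Our starting point is that a measurable function satisfies a \emph{square} Dini condition at almost every point, if oscillations are measured in negative Sobolev norms. Estimates of this kind go back to Dorronsoro \cite{Dor}. We transfer this information to the free boundary by a linearization in the manner of \cite{Mon,LM13}. To do so we use harmonic coordinates and weak norms, as in homogenization \cite{AL,AKM}. The passage from square summable flatness to area is a version of an argument of Toro \cite{Tor} and David and Toro \cite{DT}. Proposition \ref{prop:theta}(ii) adapts \cite[Section 3]{FRS24}, and Section \ref{sec:B} uses the method of Gehring \cite{Geh}. The construction in Section \ref{sec:C} is in the spirit of Wolff's snowflakes \cite{Wol}.

\subsection{Organization of the paper}

Section \ref{sec:basic} collects growth estimates and shows that $\tau$ is H\"older continuous. In Section \ref{sec:flat} the flatness of $u$ is bounded by a square function of the coefficients. Section \ref{sec:A} gives an upper and a lower estimate for the oscillation of $\tau$, and proves Theorem \ref{thm:A}. Theorems \ref{thm:B} and \ref{thm:C} are proved in Sections \ref{sec:B} and \ref{sec:C}. Two Fourier estimates are left to the appendix.

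\subsection{Notation}

\begin{tabular}{ll}
$\theta=u_t$ & the temperature\\
$Q_r^-(x,t)$ & $B_r(x)\times(t-r^2,t]$ in case (P), and $B_r(x)\times\{t\}$ in case (E)\\
$\ell(Q)$, $3Q$ & the side of a cube, and the concentric cube of side $3\ell(Q)$\\
$\|\cdot\|_{H^\sigma(B)}$ & the infimum of the $H^\sigma(\R^n)$ norms of the extensions\\
$c,C$ & positive constants
\end{tabular}

\medskip\noindent A constant is \emph{universal} if it depends only on $n$ and $\lambda$.

\section{Growth estimates and the melting time}\label{sec:basic}

We freely use the De Giorgi--Nash--Moser theory for $H$: the local maximum principle, the weak Harnack inequality, H\"older estimates and lower bounds for the Green function. The time-independent weight $\kappa$ does not affect these results; see \cite{SC}.

\begin{lem}\label{lem:nd}{\bf (Non-degeneracy)}\\
There is a universal $\e_1>0$ with the following property. If $w$ is continuous, $0\le w\le\e_1r^2$ in $Q_r^-(X)$ and $Hw\ge\lambda$ in $\{w>0\}$, then $w(X)=0$.
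\end{lem}

\pf{Lemma \ref{lem:nd}}
Take $r=1$. Considering $(w-\sigma)^+$ with $\sigma\downarrow0$, we get $Hw\ge\lambda\chi_{\{w>0\}}$. Testing with a cut-off and using Caccioppoli's inequality gives $|\{w>0\}\cap Q^-_{3/4}|\le C\e_1$. By the local maximum principle, $w\le C\e_1^{3/2}\le\e_1/4$ in $Q_{1/2}^-$. We rescale and iterate.
\qeda

Suppose that $Hv\le0$ in $\{u>0\}$, and that $(u-v)^+$ is continuous and vanishes on $\{u=0\}$. The lemma then gives
\begin{equation}\label{trick}
v\ge u-\e_1r^2\ \text{ in }Q_r^-(X)\quad\Longrightarrow\quad v(X)\ge u(X).
\end{equation}

\begin{prop}\label{prop:theta}{\bf (Estimates for the temperature)}
\begin{enumerate}
\item[(i)] $\theta$ is locally bounded and vanishes on $\{u=0\}$. In case {\rm(P)} it is a continuous subsolution. For every $t$,
\begin{equation}\label{slice}
\dv(A\nabla u(\cdot,t))=(f+\kappa\theta)\chi_{\{u>0\}}.
\end{equation}
\item[(ii)] On each compact cylinder there is $C_0$ such that $u\le C_0\theta$ and $e^{C_0t}\theta$ is non-decreasing in $t$.
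\end{enumerate}
\end{prop}

\pf{Proposition \ref{prop:theta}}
In both cases $H\theta=0$ in $\{u>0\}$, and $\theta$ has a positive lower bound on compact subsets of $\{u>0\}$. In case (E) everything is clear from convexity, except for $u\le C_0\theta$, which follows from \eqref{trick} with $v=C_0\theta$. We turn to case (P).

\step{Step 1: Boundedness}
The quotients $\theta^h=(u(\cdot,t+h)-u(\cdot,t))/h\ge0$ satisfy $H\theta^h=F_h:=h^{-1}f\chi_{\{\tau-h<t\le\tau\}}\ge0$. They are therefore bounded in $L^\infty_{\rm loc}$, and their spatial gradients are bounded in $L^2_{\rm loc}$. So $\theta$ is a bounded subsolution, and $\dv(A\nabla u)$ is locally bounded. By the elliptic Harnack inequality, $u(x,t)\le C|x-x_0|^2$ whenever $u(x_0,t)=0$.

\step{Step 2: Continuity}
Let $(x_0,t_0)\in\partial\{u>0\}$ and $\theta_r(x,t)=\theta(x_0+rx,t_0+r^2t)$. Let $m$ be the essential upper limit of $\theta$ at $(x_0,t_0)$. The weak Harnack inequality for $m+o(1)-\theta_r$ gives $\theta_r\to m$ in $L^1(B_1\times(-2,-1))$. Since
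$$\int_{-2}^{-1}\theta_r(x,t)\,dt\le r^{-2}u(x_0+rx,t_0)\le C|x|^2,$$
we must have $m=0$. Hence $\theta$ is continuous. Equation \eqref{slice} holds for almost every $t$, and then for every $t$ by taking limits from the left.

\step{Step 3: Monotonicity}
Put $q_h=\partial_t\theta^h=(\theta(\cdot,t+h)-\theta(\cdot,t))/h$. Then $q_h\ge0$ on $\{u=0\}$, so $F_hq_h\ge0$. Testing $H\theta^h=F_h$ with $\zeta^2q_h$, where $\zeta$ is a cut-off, bounds $q_h$ in $L^2_{\rm loc}$. Since $Hq_h=0$ in $\{u>0\}$, the function $q_h^-$ is a subsolution. Hence $q_h\ge-C$ locally. For a fixed radius, \eqref{trick} applies to $v=\sigma q_h+K\theta$ for all small $\sigma\ge0$, provided $K$ is large. Thus $\sigma q_h+K\theta\ge u$, which gives (ii).
\qeda

Near the free boundary we have $\kappa\theta\le1$. There, \eqref{slice}, Lemma \ref{lem:nd} and the H\"older estimate give, with universal constants,
\begin{equation}\label{growth}
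\begin{array}{l}
u(x,t)=0\quad\Longrightarrow\quad u(\cdot,t)\le Cr^2\text{ in }B_r(x),\\[2pt]
(x,t)\in\partial\{u>0\}\quad\Longrightarrow\quad u(\cdot,t)\ge cr^2\text{ in a ball of radius $cr$ inside }B_r(x).
\end{array}
\end{equation}

\begin{prop}\label{prop:holder}{\bf (H\"older continuity of the melting time)}\\
The set $D$ is open, $\Gamma_t=\{\tau=t\}$, and $\tau\in C^\gamma_{\rm loc}(D)$ for a universal $\gamma\in(0,1)$.
\end{prop}

\pf{Proposition \ref{prop:holder}}
Let $x\in\Gamma_t$ and $X=(x,t)$. Suppose that $\theta\ge Mu$ in $Q_r^-(X)$, with $r$ small. Then $v=\theta/M-u\ge0$ satisfies $Hv\le-\lambda$ in $\{u>0\}$. If $Y\in Q^-_{3r/4}(X)$ and $u(Y)\ge\e_1(r/4)^2$, then $u>0$ in $Q^-_{cr}(Y)$, and hence $v(Y)\ge cr^2$. So $Kv\ge u-\e_1(r/4)^2$ in $Q^-_{3r/4}(X)$ for a universal $K>1$. By \eqref{trick}, $\theta\ge(1+1/K)Mu$ in $Q^-_{r/2}(X)$.

Iterating, we get $\theta\ge cr^{-\gamma}u$ in $Q_r^-(X)$. By \eqref{growth} and Proposition \ref{prop:theta}(ii), some $y\in B_r(x)$ satisfies $u(y,t+s)\ge csr^{2-\gamma}$ for small $s>0$. If $u(\cdot,t+s)$ vanishes somewhere in $B_r(x)$, then $u(y,t+s)\le Cr^2$, and so $s\le Cr^\gamma$. Therefore $\tau\le t+Cr^\gamma$ in $B_r(x)$, locally uniformly in $X$.

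Together with \eqref{growth}, this gives $\Gamma_t=\{\tau=t\}$. If $\tau(x')<t<\tau(x'')$, the segment $[x',x'']$ meets $\Gamma_t$. The remaining claims follow.
\qeda

All our statements are local. Until the end of Section \ref{sec:B} we work in a small cylinder around a point $(x_*,\tau(x_*))$, $x_*\in D$. We take it so small that $\kappa\theta\le1$ and that $C_0$ times its diameter is at most one. The constants below are then universal, unless they involve the H\"older norm of $\tau$.

\section{Decay of flatness}\label{sec:flat}

\subsection{A square function for the coefficients}

Let $\varphi=(\varphi_1,\dots,\varphi_n)$ solve $\dv(A\nabla\varphi_i)=0$ in $B_{3r}(x)$. Let $\bar A$ and $\bar f$ be constants satisfying the same bounds as $A$ and $f$. Let $\beta\in(0,1)$ be the De Giorgi exponent, and $s=\beta/2$. We set
\begin{align*}
\varrho(x,r)&=r^{-n}\int_{B_{3r}(x)}|\nabla\varphi-I|^2+|A-\bar A|+|f-\bar f|,\\
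\delta(x,r)&=\inf_{L}\|r^{-1}\varphi(x+r\,\cdot)-L\|_{H^{1-s}(B_3)}+\inf_M\|(A\nabla\varphi)(x+r\,\cdot)-M\|_{H^{-1}(B_3)}\\
&\qquad+\inf_m\|f(x+r\,\cdot)-m\|_{H^{-1}(B_3)} .
\end{align*}
Here $L$ ranges over affine maps, and $M$, $m$ over constants. Note that $\delta\le C\varrho^{1/2}$.

\begin{lem}\label{lem:good}{\bf (Good points of the coefficients)}\\
For every $\eta>0$ there is $\eta'>0$ with the following property. If $\omega(x_0,5R)\le\eta'$, there are $\varphi,\bar A,\bar f$ and a set $E\subset B_R(x_0)$ such that $|B_R(x_0)\setminus E|\le\eta|B_R|$ and
$$\sup_{r\le R}\varrho(x,r)\le\eta,\qquad\int_0^R\delta(x,r)^2\,\frac{dr}r\le\eta\qquad\text{for all }x\in E .$$
\end{lem}

\pf{Lemma \ref{lem:good}}
Take $R=1$. Let $\bar A,\bar f$ be the averages over $B=B_5(x_0)$, and let $\varphi(x)=x$ on $\partial B$. The energy estimate gives
\begin{equation}\label{phi}
\int_B|\nabla\varphi-I|^2\le C\int_B|A-\bar A|^2\le C\omega(x_0,5).
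\end{equation}
Apply Lemma \ref{lem:planch} to $\varphi-x$, $A\nabla\varphi-\bar A$ and $f-\bar f$, extended by zero. This gives $\int_{B_1(x_0)}\int_0^1\delta^2\frac{dr}r\,dx\le C\eta'$. We conclude by Chebyshev's inequality and the maximal function theorem.
\qeda

\subsection{Improvement of flatness}

Let $\mathcal P$ be the family of functions $h(z)=\frac12((\xi\cdot z+b)^+)^2$, with $\xi\in\R^n$ and $b\in\R$. For $y\in D$, define
$$u_{y,r}(z)=\frac{u(y+rz,\tau(y))}{r^2},\qquad e(y,r)=\inf_{h\in\mathcal P}\|u_{y,r}-h\|_{L^2(B_1)}.$$
Let $\vartheta(y,r)$ be the supremum of $\theta$ over $Q_r^-(y,\tau(y))$ in case (P), and zero in case (E).

The functions $u_{y,r}$ are uniformly H\"older continuous and satisfy \eqref{growth}. Hence, if $e(y,r)$ is small, the infimum is attained, and
\begin{equation}\label{par}
c\le|\xi|\le C,\qquad b=o(1),\qquad u_{y,r}=0\ \text{ in }B_{1-o(1)}\cap\{\xi\cdot z\le-o(1)\}
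\end{equation}
uniformly as $e(y,r)\to0$.

\begin{prop}\label{prop:imp}{\bf (Decay estimate)}\\
There are universal $\rho,q\in(0,1)$ and $\e_2,K,C>0$ such that $\bar e=e+K\vartheta$ has the following property. If $y\in B_r(x)$, $\varrho(x,r)\le\e_2$ and $\bar e(y,r)\le\e_2$, then
$$\bar e(y,\rho r)\le q\,\bar e(y,r)+C\delta(x,r).$$
\end{prop}

\pf{Proposition \ref{prop:imp}}
\step{Step 1: Reduction}
By \eqref{par} and monotonicity in $t$, $\theta$ vanishes on a fixed portion of $Q_r^-(y,\tau(y))$. The weak Harnack inequality gives $\vartheta(y,r/2)\le q'\vartheta(y,r)$ with $q'<1$. So it suffices to prove
\begin{equation}\label{imp}
e(y,\rho r)\le\tfrac12e(y,r)+C_1\big(\delta(x,r)+\vartheta(y,r)\big)
\end{equation}
for some $\rho\le1/2$, and then to take $K=2C_1/(1-q')$.

Suppose that \eqref{imp} fails along a sequence of problems with $C_1\to\infty$ and $\e_2\to0$. We omit the index, and rescale so that $y=0$, $r=1$, $\varphi(0)=0$ and $u=u_{y,r}$. Put $e=e(0,1)$. Since $e(0,\rho)\le\rho^{-2-n/2}e$, we have $\delta+\vartheta=o(e)$.

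Let $h\in\mathcal P$ be optimal, with parameters $\xi,b$. Along a subsequence, $\xi\to\xi_0\ne0$, $b\to0$, and $A$ converges in measure to a constant matrix $A_0$. Also $\varphi\to z$ in $H^1(B_2)$ and uniformly in $B_1$. The almost optimal maps $L$ in the definition of $\delta$ tend to the identity.

\step{Step 2: An exact solution close to $h$}
Choose $\xi',b'$ so that $\xi'\cdot L(z)+b'=\xi\cdot z+b$. Put
$$\Psi=\xi'\cdot\varphi+b',\qquad U=\tfrac12(\Psi^+)^2,\qquad g=A\nabla\Psi\cdot\nabla\Psi\ge0.$$
Then $\|U-h\|_{L^2(B_1)}\le C\delta$ and $\dv(A\nabla U)=g\chi_{\{U>0\}}$. For $\zeta\in C_c^\infty(B_1)$, the equation $\dv(A\nabla\Psi)=0$ gives
$$\int g\zeta=-\int(\Psi-\xi\cdot z-b)\,A\nabla\Psi\cdot\nabla\zeta+\int\xi\cdot A\nabla\Psi\;\zeta .$$
By the De Giorgi and Caccioppoli estimates, $\int_{B_\sigma(z)}|\nabla\Psi|^2\le C\sigma^{n-2+2\beta}$ for $z\in B_1$ and $\sigma\le1/2$. By Lemma \ref{lem:trace}, the first term on the right is at most $C\delta\|\nabla\zeta\|_{L^2}$. In the second term, $A\nabla\Psi$ is within $C\delta$ of a constant in $H^{-1}$. Writing $\tilde f=f+\kappa\theta$, we conclude that there is a constant $a$ with
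\begin{equation}\label{rhs}
\|\tilde f-g-a\|_{H^{-1}(B_1)}\le C(\delta+\vartheta)=o(e).
\end{equation}

\step{Step 3: Energy estimate}
Let $v=u-U$, so that $\|v\|_{L^2(B_1)}\le(1+o(1))e$. We have
$$\big(\tilde f\chi_{\{u>0\}}-g\chi_{\{U>0\}}\big)v=(\tilde f-g)v+\tilde fU\chi_{\{u=0\}}+gu\chi_{\{U=0\}}\ge(\tilde f-g)v .$$
Test the difference of the two equations with $\zeta^2v$, where $\zeta$ is a cut-off equal to one in $B_{3/4}$. By \eqref{rhs},
$$\int_{B_{3/4}}|\nabla v|^2\le C(e^2+|a|e).$$
On compact subsets of $B_1\cap\{\xi_0\cdot z>0\}$, both $u$ and $U$ are eventually positive, so $\dv(A\nabla v)=\tilde f-g$ there. Testing with a fixed bump function gives $|a|\le C\|\nabla v\|_{L^2(B_{3/4})}+o(e)$. Hence $|a|+\|v\|_{H^1(B_{3/4})}\le Ce$.

\step{Step 4: Conclusion}
Along a subsequence, $v/e\to v_0$ weakly in $H^1(B_{3/4})$ and strongly in $L^2(B_{3/4})$. By \eqref{par} and the uniform convergence of $\Psi$, we have $v_0=0$ in $\{\xi_0\cdot z<0\}$. In the other half ball, $\dv(A_0\nabla v_0)$ is a universally bounded constant. So $v_0$ is smooth up to the hyperplane, and
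$$v_0(z)=(\xi_1\cdot z+b_1)(\xi_0\cdot z)^++O(|z|^3)$$
for some $\xi_1,b_1$, with a universal bound on the remainder.

Let $\tilde h\in\mathcal P$ have parameters $\xi+e\xi_1$ and $b+eb_1$. Then $(\tilde h-h)/e\to(\xi_1\cdot z+b_1)(\xi_0\cdot z)^+$. Therefore $e(0,\rho)\le(C\rho+o(1))e$. This is a contradiction if $\rho$ is fixed with $C\rho<1/2$.
\qeda

\begin{cor}\label{cor:iter}{\bf (Iteration)}\\
For every $\e>0$ there is $\e'>0$ with the following property. Suppose that $\bar e(y,r_0)\le\e'$. Suppose also that for each $r\in[r_1,r_0]$ we have $\varrho(x,r)\le\e'$ for some $x\in B_r(y)$ and some $\varphi,\bar A,\bar f$. Then $\bar e(y,r)\le\e$ for $r\in[r_1,r_0]$. If $x$ and $\varphi$ do not depend on $r$, then also
$$\int_{r_1}^{r_0}e(y,r)^2\,\frac{dr}r\le C\e^2+C\int_0^{r_0}\delta(x,r)^2\,\frac{dr}r .$$
\end{cor}

\pf{Corollary \ref{cor:iter}}
For $r\in[\rho r_0,r_0]$ we have $\bar e(y,r)\le C\e'$. The first claim follows by induction from Proposition \ref{prop:imp} and $\delta\le C\varrho^{1/2}$. For the second, take $L^2(dr/r)$ norms in the same inequality.
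\qeda

To start the iteration we use the following theorem of Caffarelli \cite{Caf77,Caf98}.

\begin{thm}\label{thm:caf}{\bf (Global solutions)}\\
Let $v\ge0$ solve $\Delta v=\chi_{\{v>0\}}$ in $\R^n$, with quadratic growth and $0\in\partial\{v>0\}$. Then $\{v=0\}$ is convex. If this set is not contained in a hyperplane, then $v(rz)/r^2$ converges to an element of $\mathcal P$ as $r\to0$.
\end{thm}

By a linear change of variables, the same holds for any constant $A$ and $f$.

\section{Regularity results for measurable coefficients}\label{sec:A}

\subsection{A packing estimate}

\begin{prop}\label{prop:pack}{\bf (Packing of the free boundary)}\\
There are universal $\eta_3,\e_3,C>0$ with the following property. Let $E$ be given by Lemma \ref{lem:good} with $\eta\le\eta_3$, and let $r_0\le R$. Fix $t$, and let $y_i\in\Gamma_t$ be points of a ball of radius $r_0$ with $\bar e(y_i,r_0)\le\e_3$. If the balls $B_{r_i}(y_i)$, $r_i\le r_0$, are disjoint and each of them meets $E$, then
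$$\sum_ir_i^{n-1}\le Cr_0^{n-1}.$$
\end{prop}

\pf{Proposition \ref{prop:pack}}
By Corollary \ref{cor:iter} we may assume that $e_i(r):=e(y_i,r)\le\e$ on $[r_i,r_0]$, with $\e$ as small as we wish, and that $\int_{r_i}^{r_0}e_i^2\,dr/r\le1$.

\step{Step 1: Approximating surfaces}
Choose a radial $k\in C_c^\infty(B_{1/2})$ with $\int(z_1^+)^2k=0$ and $\int z_1^+k=1$. Put
$$F(x,r)=r^{-2}\int u(x+rz,t)k(z)\,dz,\qquad S_r=\{F(\cdot,r)=0\}.$$
If $u(\cdot,t)$ is replaced by $h\in\mathcal P$, then $F$ becomes $|\xi|^2\Phi\big((\xi\cdot x+b)/(|\xi|r)\big)$, where $\Phi$ is smooth, $\Phi(0)=0$ and $\Phi'(0)=1$. Near the hyperplane, the zero set of this function is the hyperplane itself, for every $r$.

After rescaling at $(y_i,r)$, the function $F$ differs from such a model by $O(e_i(r))$ in $C^2$. In view of \eqref{par}, there is thus a universal $a\in(0,1/4)$ such that the following holds for $r_i\le r\le r_0$. In $B_{ar}(y_i)$ we have $\nabla F\ne0$, and $S_r$ is a graph of small slope which passes within $o(1)r$ of $y_i$ as $\e\to0$. On this graph, the normal velocity $V=-F_r\nabla F/|\nabla F|^2$ and the mean curvature $\vec H$ satisfy
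$$|V|\le Ce_i(r),\qquad|\vec H|\le Ce_i(r)/r .$$

\step{Step 2: Transport to the largest scale}
The disc $D_i=S_{r_i}\cap B_{ar_i/4}(y_i)$ has area at least $cr_i^{n-1}$. Move it along the field $V$ from $r=r_i$ to $r=r_0$. Its image at scale $r$ lies in $S_r\cap B_{ar_i/4+C\e r}(y_i)\subset B_{ar/2}(y_i)$, so Step 1 applies throughout. The logarithm of the area element changes by at most
$$\int_{r_i}^{r_0}|V||\vec H|\,dr\le C\int_{r_i}^{r_0}e_i^2\,\frac{dr}r\le C .$$
If $r_i\le r_j$ and $i\ne j$, the image of $D_i$ at scale $r_j$ is disjoint from $D_j$, because $|y_i-y_j|\ge r_j$. The images remain disjoint at larger scales, since $V$ does not depend on $i$. The final images are covered by boundedly many of the graphs $S_{r_0}\cap B_{ar_0}(y_i)$. Their total area is therefore at most $Cr_0^{n-1}$.
\qeda

\subsection{An energy estimate}

The next result bounds the set where the free boundary moves fast. It uses no flatness.

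\begin{prop}\label{prop:energy}{\bf (Lower bound for the oscillation of $\tau$)}\\
Let $0<r'\le r$, $\sigma>0$ and $h=\sigma r'$. Suppose that $B_{4r}(x_0)\times[\inf_{B_{4r}(x_0)}\tau-4h,\,t_*]$ lies in the cylinder fixed in Section \ref{sec:basic}. Put $M=\sup_{B_{4r}(x_0)}\theta(\cdot,t_*)$. Then
$$\Big|\Big\{y\in B_r(x_0):\ \tau(y)\le t_*-4h,\ \osc_{B_{r'}(y)}\tau\le\sigma r'\Big\}\Big|\le C\sigma^2M^2r^{n-2}.$$
\end{prop}

\pf{Proposition \ref{prop:energy}}
Take $x_0=0$.

\step{Step 1: Reduction}
Let $y$ belong to the set in question. By \eqref{growth}, $B_{r'}(y)$ contains a ball of radius $cr'$ in which $u(z,\tau(z)+h)\ge u(z,\tau(y))\ge cr'^2$. By Vitali's lemma, it suffices to prove
\begin{equation}\label{en}
\int_{B_{2r}\cap\{\tau\le t_*-3h\}}u(z,\tau(z)+h)\,dz\le Ch^2M^2r^{n-2}.
\end{equation}

\step{Step 2: Proof of \eqref{en}}
Take times $t_{-1}<t_0<\dots<t_J$ with step $2h$, where $t_J$ is $t_*$ or $t_*-h$, and $t_0$ is the last one with $t_0\le\inf_{B_{4r}}\tau$. Put
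$$V_j=e^{C_0(t_j-t_0)}\,\frac{u(\cdot,t_j)-u(\cdot,t_{j-1})}{2h},\qquad L_j=\{t_{j-1}\le\tau<t_j\}.$$
By Proposition \ref{prop:theta}, in $B_{4r}$ we have $0=V_0\le V_1\le\dots\le V_J\le C_2M$ and
$$\dv(A\nabla V_j)\ge\frac\lambda{2h}\chi_{L_j}-\frac{CM}{r^2}.$$
Let $\psi\ge0$ solve the obstacle problem $\dv(A\nabla\psi)=KMr^{-2}\chi_{\{\psi>0\}}$ in $B_{4r}$, with $\psi=C_2M$ on the boundary. By the elliptic case of Lemma \ref{lem:nd}, $\psi=0$ in $B_{2r}$ for a large universal $K$.

The functions $w_j=(V_j-\psi)^+\in H^1_0(B_{4r})$ increase with $j$. We test the inequality for $V_j-\psi$ with $w_j-w_{j-1}\ge0$, which vanishes outside $\{w_j>0\}$. With $\mathcal E_j=\frac12\int A\nabla w_j\cdot\nabla w_j$, this gives
$$\frac\lambda{2h}\int_{L_j}(w_j-w_{j-1})-\frac{CM}{r^2}\int(w_j-w_{j-1})\le-\int A\nabla w_j\cdot\nabla(w_j-w_{j-1})\le\mathcal E_{j-1}-\mathcal E_j .$$
On $L_j\cap B_{2r}$ we have $w_{j-1}=0$ and $w_j\ge u(\cdot,t_j)/(2h)$. Summing over $j$ and using $w_0=0$, we obtain
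$$\sum_j\int_{L_j\cap B_{2r}}u(z,t_j)\,dz\le Ch^2M^2r^{n-2}.$$
For each $z$ in \eqref{en}, one of the two grids contains a time $t_j\in(\tau(z)+h,\tau(z)+2h]$, and then $z\in L_j$. This proves \eqref{en}.
\qeda

\subsection{Differentiability of the melting time}

\pf{Theorem \ref{thm:A}}
\step{Step 1: Almost every point has flat scales}
We first show that, for almost every $x$, the contact set $\{\tau\ge\tau(x)\}$ has positive upper density at $x$. Let $Z_k$ be the set of $x$ such that this contact set fills at most a fraction $2^{-n-4}$ of $B_r(x)$, for all $r\le1/k$. If $|Z_k|>0$, there is a ball $B$ of radius $r\le1/(2k)$ with $|Z_k\cap B|\ge|B|/2$. Choose $x\in Z_k\cap B$ with $\tau(x)$ not above a median of $\tau$ on $Z_k\cap B$. Then $\{\tau\ge\tau(x)\}$ fills at least a quarter of $B\subset B_{2r}(x)$, a contradiction.

Let $x$ be such a point, and also a Lebesgue point of $A$ and $f$. Along a sequence of radii, $u_{x,r}$ converges to a global solution with constant coefficients, whose contact set has positive measure. By Theorem \ref{thm:caf} and Proposition \ref{prop:theta}(i), $\liminf_{r\to0}\bar e(x,r)=0$.

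\step{Step 2: Differentiability}
Apply Lemma \ref{lem:good}, with $\eta=\min(\eta_3,1/2)$, to all rational balls which satisfy its hypothesis. The union of the resulting sets has positive upper density at every Lebesgue point of $A$ and $f$. So it has full measure.

Let $E$ be one of these sets, and let $x\in E$ be as in Step 1. Choose $r_0\le R$ with $\bar e(x,r_0)<\e_3$. By continuity, $\bar e(\cdot,r_0)\le\e_3$ in a ball $U$ centred at $x$, of radius less than $r_0$.

Let $B_{2r_i}(x_i)\subset U$ be disjoint balls with $x_i\in E$. For each $t$, pick a point $y_i\in\Gamma_t\cap B_{r_i}(x_i)$ whenever there is one, and apply Proposition \ref{prop:pack}. Integrating in $t$ gives
$$\sum_ir_i^{n-1}\osc_{B_{r_i}(x_i)}\tau\le Cr_0^{n-1}\osc_U\tau .$$
By Vitali's lemma, the points $y\in E\cap U$ with $\limsup_{r\to0}r^{-1}\osc_{B_r(y)}\tau>N$ form a set of measure $O(1/N)$. Stepanov's theorem shows that $\tau$ is differentiable almost everywhere in $E\cap U$. Countably many such sets cover almost all of $D$.

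\step{Step 3: The gradient does not vanish}
Fix a small ball $B_r(x_0)$ and a time $t_*$ slightly larger than $\sup_{B_r(x_0)}\tau$. Letting $r'\to0$ in Proposition \ref{prop:energy}, we get $|B_r(x_0)\cap\{\nabla\tau=0\}|\le C\sigma^2M^2r^{n-2}$ for every $\sigma>0$. So $\nabla\tau\ne0$ almost everywhere.

\step{Step 4: The expansion}
Let $D^*$ be the set of Lebesgue points of $A$ and $f$ at which $\tau$ is differentiable with non-zero gradient. Fix $x_0\in D^*$ and $t\in\R$. By \eqref{slice} and \eqref{growth}, every subsequential limit $v$ of the first quotient in \eqref{exp} satisfies
$$\dv(A(x_0)\nabla v)=f(x_0)\chi_{\{p\cdot x<t\}},\qquad v=0\text{ in }\{p\cdot x>t\}.$$
The difference between $v$ and the claimed limit is analytic and vanishes in a half-space. Hence it is zero. Monotonicity in $t$ makes the convergence locally uniform. The convergence of $\theta$ follows by taking difference quotients in $t$, since $e^{C_0t}\theta$ is monotone.

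The set $\Gamma_t$ has a tangent plane at each point of $\Gamma_t\cap D^*$, so the latter set is rectifiable. Finally, $H\theta=f\,\partial_t\chi_{\{t>\tau\}}$, and $D^*$ is a countable union of sets on which $\tau$ is Lipschitz. The coarea formula gives \eqref{flux}.
\qeda

\section{Regularity results for coefficients of small oscillation}\label{sec:B}

We now assume the hypothesis of Theorem \ref{thm:B}. After shrinking the cylinder, we have $\omega\le\e_0$ and $\vartheta\le\e_0$ at all points and scales considered. For a closed dyadic cube $Q$, put
$$w(Q)=\frac1{\ell(Q)}\osc_{3Q}\tau .$$
Let $w_r$ be the function equal to $w(Q)$ on each dyadic cube $Q$ of side $r$. We call $Q$ \emph{flat} if $\bar e(y,r)\le\e_3$ for all $y\in5nQ$ and all $r\le5n\ell(Q)$.

\begin{prop}\label{prop:rh}{\bf (Higher integrability in flat cubes)}\\
There is a universal $p_0>1$ such that, if $\e_0$ is small, $Q_0$ is flat and $r\le\ell(Q_0)$, then
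$$\Big(\frac1{|Q_0|}\int_{Q_0}w_r^{p_0}\Big)^{1/p_0}\le\frac C{\ell(Q_0)}\osc_{5Q_0}\tau .$$
\end{prop}

\pf{Proposition \ref{prop:rh}}
Let $\mathcal Q$ be the family of dyadic cubes $Q$ with $\ell(Q)\ge r$ and $3Q\subset5Q_0$. Fix $Q\in\mathcal Q$ and write $\ell=\ell(Q)$.

\step{Step 1: An upper bound on most of $Q$}
Let $E$ be given by Lemma \ref{lem:good} for the ball concentric with $Q$ of radius $R=4\sqrt n\,\ell$. Let $G$ be the union of the dyadic cubes $Q'\subset Q$ of side $r$ which meet $E$.

For each $t$, pick a point of $\Gamma_t\cap3Q'$ whenever there is one. The balls of radius $4\sqrt n\,r$ around these points meet $E$, and they split into boundedly many disjoint families. By Proposition \ref{prop:pack}, there are at most $C(\ell/r)^{n-1}$ of them. Integrating over $t\in\tau(3Q)$, we get
\begin{equation}\label{up}
\int_Gw_r\le Cw(Q)|Q|,\qquad|Q\setminus G|\le C\eta|Q| .
\end{equation}
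Here $\eta$ is as small as we wish if $\e_0$ is small.

\step{Step 2: A lower bound on a fixed portion of $5Q$}
Let $t_0=\tau(y_0)$ and $t_0+T_0$ be the minimum and the maximum of $\tau$ on $3Q$. By \eqref{growth}, $u(\cdot,t_0+T_0)\le C\ell^2$ in $B_{4\ell}(y_0)$. Proposition \ref{prop:theta}(ii) then gives $\theta(\cdot,t_*)\le C\ell^2/T_0$ in this ball, where $t_*=t_0+T_0/2$. Again by \eqref{growth}, $\tau\le t_0$ on a subset of $B_\ell(y_0)$ of measure $c\ell^n$.

Apply Proposition \ref{prop:energy} in $B_\ell(y_0)$ with $r'=r$ and $\sigma=c'T_0/\ell$. It shows that $w_r\le\sigma$ on a part of this subset of measure at most $Cc'^2\ell^n$. Taking $c'$ small, we obtain
\begin{equation}\label{low}
|\{y\in5Q:\ w_r(y)>cw(Q)\}|\ge c|Q| .
\end{equation}

\step{Step 3: Self-improvement}
For $Q\in\mathcal Q$, let $d(Q)$ be the distance from its centre to $\partial(5Q_0)$, and put $W(Q)=d(Q)w(Q)$. Let $g=W(Q)$ on the cubes $Q\in\mathcal Q$ of side $r$, and $g=0$ elsewhere. Put $\mu(\sigma)=|\{g>\sigma\}|$ and $\sigma_0=100n\osc_{5Q_0}\tau$.

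Let $\sigma\ge\sigma_0$, and let $Q_i$ be the maximal cubes of $\mathcal Q$ with $W(Q_i)>\sigma$. They cover $\{g>\sigma\}$ and satisfy $d(Q_i)\ge100n\,\ell(Q_i)$. So their parents belong to $\mathcal Q$, and $W(Q_i)\le C\sigma$. Moreover $g$ is comparable to $d(Q_i)w_r$ in $5Q_i$.

Let $N>1$ and $\eta\le1/N$. By \eqref{up}, $\int_{Q_i}\min(g,N\sigma)\le C\sigma|Q_i|$. By \eqref{low} and Vitali's lemma, $|\bigcup Q_i|\le C\mu(c_1\sigma)$. Hence
$$\int_\sigma^{N\sigma}\mu\le C_3\,\sigma\,\mu(c_1\sigma)\qquad\text{for }\sigma\ge\sigma_0,$$
where $C_3$ and $c_1\in(0,1)$ are universal and independent of $N$. Multiply by $\sigma^{p_0-2}$, with $1<p_0\le2$, and integrate. This gives
$$N^{1-p_0}\log N\int_{N\sigma_0}^\infty\sigma^{p_0-1}\mu(\sigma)\,d\sigma\le C_3c_1^{-2}\int_{c_1\sigma_0}^\infty\sigma^{p_0-1}\mu(\sigma)\,d\sigma .$$
Choose $\log N=4C_3c_1^{-2}$, and then $p_0$ with $N^{p_0-1}\le2$. Since $g$ is bounded, the part of the right side with $\sigma>N\sigma_0$ can be absorbed. Thus $\int g^{p_0}\le C\sigma_0^{p_0}|Q_0|$. As $g\ge\ell(Q_0)w_r$ in $Q_0$, the proof is complete.
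\qeda

\begin{lem}\label{lem:nonflat}{\bf (Number of non-flat cubes)}\\
If $\e_0$ is small, the number of non-flat dyadic cubes of side $r$ near $x_*$ is $O(r^{1-n-\gamma/2})$.
\end{lem}

\pf{Lemma \ref{lem:nonflat}}
\step{Step 1: A dichotomy}
We claim that for each $\sigma>0$ there is $\rho_0>0$ such that, if $\e_0$ and $R$ are small, one of the following holds at each $y$:
\begin{enumerate}
\item[(a)] $\{\tau\ge\tau(y)\}\cap B_R(y)$ lies within distance $\sigma R$ of a hyperplane through $y$;
\item[(b)] $\bar e(y,r)\le\e_3$ for all $r\le\rho_0R$.
\end{enumerate}
Suppose not, and take a sequence of counterexamples with $\rho_0,\e_0,R\to0$. The functions $u_{y,R}$ converge to a global solution with constant coefficients, whose contact set does not lie in a hyperplane. By Theorem \ref{thm:caf}, for each $\e'>0$ there is a fixed $\rho_1$ with $\bar e(y,\rho_1R)\le\e'$ far along the sequence. By \eqref{phi}, at every scale $r$ we can choose $\varphi$ with $\varrho(y,r)\le C\e_0$. Corollary \ref{cor:iter} now gives $\bar e(y,r)\le\e_3$ for all $r\le\rho_1R$, a contradiction.

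\step{Step 2: Covering}
Let $Z$ be the set of $y$ with $\bar e(y,r')>\e_3$ for some $r'\le5nr$. If $R\ge5nr/\rho_0$ is small, (a) holds at every $y\in Z$. Let $B$ be a ball of radius $R/2$. Apply (a) at a point which minimizes $\tau$ on $Z\cap B$, or along a minimizing sequence. It follows that $Z\cap B$ lies within $\sigma R$ of a hyperplane. So $Z\cap B$ is covered by $C\sigma^{1-n}$ balls of radius $\sigma R/2$.

Fix a universal $\sigma$ with $C\le\sigma^{-\gamma/2}$ and iterate. Then $Z$ is covered by $O(r^{1-n-\gamma/2})$ balls of radius $r$. Finally, if $Q$ is a non-flat cube of side $r$, then $5nQ$ meets $Z$.
\qeda

\pf{Theorem \ref{thm:B}}
Fix $p\in(1,p_0]$ with $(1-\gamma)p<1-\gamma/2$. Let $U$ be a small dyadic cube near $x_*$, and let $r\le\ell(U)$. Decompose $U$ into its maximal flat dyadic subcubes of side at least $r$, and the remaining cubes of side $r$. Each cube other than $U$ in this decomposition is non-flat or has a non-flat parent. By Lemma \ref{lem:nonflat}, there are $O(\ell^{1-n-\gamma/2})$ such cubes of side $\ell$. By Propositions \ref{prop:holder} and \ref{prop:rh}, on each of them $\int w_r^p=O(\ell^{\,n-(1-\gamma)p})$. Summing over dyadic $\ell$, we get
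$$\sup_r\int_Uw_r^p\le C\sum_\ell\ell^{\,1-\gamma/2-(1-\gamma)p}<\infty .$$
The gradient of a mollification of $\tau$ at scale $r$ is bounded by $Cw_r$. Hence $\tau\in W^{1,p}_{\rm loc}(D)$.

Let $O\Subset D$ be open, inside a fixed compact set, and let $F\subset O$ be compact. Cover $\Gamma_t\cap F$ by dyadic cubes of side $r$. By Fatou's lemma and H\"older's inequality,
$$\int\HH^{n-1}(\Gamma_t\cap F)\,dt\le C\liminf_{r\to0}\int_Ow_r\le C|O|^{1-1/p}.$$
By exhaustion, the same bound holds with $O$ in place of $F$. So $\Gamma_t$ has locally finite measure for almost every $t$. Taking for $O$ neighbourhoods of small measure of the null set $D\setminus D^*$, we also get $\HH^{n-1}(\Gamma_t\setminus D^*)=0$ for almost every $t$. Theorem \ref{thm:A} gives the remaining claims.
\qeda

\section{Free boundaries of infinite length}\label{sec:C}

\pf{Theorem \ref{thm:C}}
We work with functions which are $2\pi$-periodic in $x_1$, that is, on the cylinder $\mathbb T\times(0,3)$.

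\step{Step 1: Solutions with prescribed melting time}
Let $\tau$ be smooth, without critical points, and equal to $x_2$ for $x_2\notin(1/2,5/2)$. For $0<t<3$, let $\theta^t$ be harmonic in $\{\tau<t\}$, equal to $t$ on $\{x_2=0\}$ and zero on $\{\tau\ge t\}$. It increases with $t$. By the coarea formula, $u=\int_0^t\theta^{t'}dt'$ solves \eqref{eq} in case (E), with $A=I$ and
$$f(x)=|\nabla\theta^{\tau(x)}(x)|\,|\nabla\tau(x)| .$$
We start from $\tau_0=x_2$, for which $f_0=1$.

\step{Step 2: A corrugated half-plane}
For small $\e\ge0$, let $P$ be harmonic in $\{z_2<-\e\cos z_1\}$ and zero on the boundary, with $P+z_2$ bounded. Put $J(\e,z_1)=(1+\e^2\sin^2z_1)^{1/2}$, and let $\Phi(\e,z_1)$ be $J$ times the boundary value of $|\nabla P|$. Then $\Phi(0,\cdot)=1$ and $\Phi=1+\e\cos z_1+O(\e^2)$. Also $\Phi$ has mean one in $z_1$, by conservation of flux. Hence, locally uniformly in $\alpha\in\mathbb C$,
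$$\frac1{2\pi}\int_0^{2\pi}J\,\Phi^\alpha\,dz_1=1+\frac{\e^2}4\big(1+\alpha(\alpha-1)\big)+O(\e^3).$$
Fix a small $\sigma>0$. By Rouch\'e's theorem, there is $\alpha$ close to $(1+i)/2$ for which this mean equals $1+\sigma^2/8$ when $\e=\sigma$.

Let $I=\{m>0:|\log m|\le\pi/(2\,{\rm Im}\,\alpha)\}$. Put $G(m)={\rm Re}\,m^\alpha$ on $I$ and $G=0$ elsewhere. Then $G$ is continuous and non-negative, and $G(m)\ge{\rm Re}\,m^\alpha$ in a fixed neighbourhood of $I$. Therefore
\begin{equation}\label{gain}
\frac1{2\pi}\int_0^{2\pi}J(\sigma,z_1)\,G\big(m\Phi(\sigma,z_1)\big)\,dz_1\ge\Big(1+\frac{\sigma^2}8\Big)G(m)\qquad\text{for }m\in I .
\end{equation}

\step{Step 3: The inductive step}
Given $\tau_j$ and $f_j$, let $\psi$ be the $\mathbb T$-valued function which is constant along the gradient lines of $\tau_j$ and equals $x_1$ on $\{x_2=0\}$. Then $\nabla\psi\ne0$ and $\nabla\psi\perp\nabla\tau_j$. Fix smooth cut-offs $\zeta_1,\zeta_2$ with values in $[0,1]$. We take $\zeta_1=1$ on $I$, with compact support in $(0,\infty)$, and $\zeta_2=1$ on $[1,2]$, with support in $(3/4,9/4)$. For a large integer $k$, set
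$$\e(x)=\sigma\,\zeta_1(f_j(x))\,\zeta_2(\tau_j(x)),\qquad\tau_{j+1}=\tau_j+\frac\e k\,\frac{|\nabla\tau_j|}{|\nabla\psi|}\cos(k\psi).$$
Then $|\nabla\tau_{j+1}|=J(\e,k\psi)|\nabla\tau_j|+O(1/k)$, so $\tau_{j+1}$ is admissible in Step 1.

The level sets move by $O(1/k)$. By the maximum principle, $|\theta^t_{j+1}-\theta^t_j|=O(1/k)$. Blow up at scale $1/(k|\nabla\psi|)$ around any convergent sequence of points. The level sets of $\tau_{j+1}$ converge smoothly to a cosine curve. The functions $\theta_{j+1}$ converge, in $C^1$ up to the boundary, to a harmonic function which vanishes on this curve and stays at bounded distance from a linear function of slope $|\nabla\theta_j|$. By the Phragm\'en--Lindel\"of principle, the limit is $|\nabla\theta_j|P$. Consequently
\begin{equation}\label{fnew}
f_{j+1}=f_j\,\Phi(\e,k\psi)+o(1)\qquad\text{uniformly as }k\to\infty .
\end{equation}
Let $\Lambda_j(t)=\int_{\{\tau_j=t\}}G(f_j)\,d\HH^1$. Average over the fast variable $k\psi$, and use \eqref{gain} and \eqref{fnew}. For $k$ large this gives
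$$\Lambda_{j+1}(t)\ge\Big(1+\frac{\sigma^2}{16}\Big)\Lambda_j(t)\qquad\text{for all }t\in[1,2].$$
Since $G$ is bounded, $\HH^1(\{\tau_j=t\})\to\infty$ uniformly on $[1,2]$.

\step{Step 4: Passage to the limit}
We choose $k=k_j$ so large that the errors in \eqref{fnew} have a small sum. Since $\Phi=1$ where $f_j$ lies outside the support of $\zeta_1$, the functions $f_j$ stay between fixed positive constants. Put $X_i=\nabla\tau_i/|\nabla\tau_i|$. We also require, for all $t$ and all $i\le j$,
$$(1+\|\dv X_i\|_{L^\infty})\,\big|\{\tau_{j+1}<t\}\,\triangle\,\{\tau_j<t\}\big|\le2^{-j}.$$
Then $\chi_{\{\tau_j<t\}}$ converges in $L^1$ to a characteristic function $\chi^t$. Testing with $X_i$ shows that the perimeter of $\chi^t$ is at least $\HH^1(\{\tau_i=t\})-C$ for every $i$. So it is infinite for $t\in[1,2]$.

Along a subsequence, $f_j\to f$ weakly-$*$ and $u_j\to u$ locally uniformly. We have $\Delta u=f\chi^t$, and $u=0$ almost everywhere on $\{\chi^t=0\}$. Since $\Delta u=0$ almost everywhere on $\{u=0\}$, it follows that $\chi^t=\chi_{\{u>0\}}$ almost everywhere. Finally, $u$ is convex in $t$ and vanishes at $t=0$, so $u_t\ge u/t$. Thus $u$ solves \eqref{eq}. For $t\in[1,2]$, its free boundary lies in $\mathbb T\times[1/2,5/2]$ and has infinite length.
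\qeda

\section{Appendix: two Fourier estimates}

\begin{lem}\label{lem:planch}{\bf (Square function estimate)}\\
Let $0<s<1$, $g\in L^2(\R^n)$ and $\phi\in H^1(\R^n)$. Then, with $m$ constant and $L$ affine,
\begin{align*}
\int_{\R^n}\int_0^\infty\inf_m\|g(x+r\,\cdot)-m\|^2_{H^{-1}(B_3)}\frac{dr}r\,dx&\le C\|g\|^2_{L^2},\\
\int_{\R^n}\int_0^\infty\inf_L\|r^{-1}\phi(x+r\,\cdot)-L\|^2_{H^{1-s}(B_3)}\frac{dr}r\,dx&\le C\|\nabla\phi\|^2_{L^2}.
\end{align*}
\end{lem}

\pf{Lemma \ref{lem:planch}}
For fixed $r$, split the function into the frequencies $|\xi|\le1/r$ and $|\xi|>1/r$. For the low frequencies, use Poincar\'e's inequality in $B_3$. For the high frequencies, multiply by a cut-off $\zeta$ and use
$$\int_{\R^n}\|\zeta\,v(x+\cdot)\|^2_{H^\sigma}\,dx\le C\|v\|_{H^\sigma}^2,$$
which follows from Plancherel's theorem. The two integrals in $x$ are then bounded by constant multiples of
$$\int\min(|r\xi|^2,|r\xi|^{-2})\,|\hat g|^2\,d\xi\qquad\text{and}\qquad\int\min(|r\xi|^2,|r\xi|^{-2s})\,|\xi|^2|\hat\phi|^2\,d\xi .$$
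It remains to integrate with respect to $dr/r$.
\qeda

\begin{lem}\label{lem:trace}{\bf (Trace inequality)}\\
Let $0<s<\beta<1$, and let $\mu$ be a measure with $\mu(B_\sigma(z))\le C\sigma^{n-2+2\beta}$ for all $z$ and all $\sigma\le1$. Then $\|v\|_{L^2(\mu)}\le C\|v\|_{H^{1-s}(\R^n)}$.
\end{lem}

\pf{Lemma \ref{lem:trace}}
Write $v=\sum_{j\ge0}v_j$, with $v_j$ the Littlewood--Paley piece at frequency $2^j$. Then $|v_j|^2\le Ck_j*|v_j|^2$, where $k_j(z)=2^{jn}(1+2^j|z|)^{-n-1}$. Since $k_j*\mu\le C2^{j(2-2\beta)}$,
$$\|v_j\|_{L^2(\mu)}\le C2^{j(1-\beta)}\|v_j\|_{L^2}\le C2^{-j(\beta-s)}\|v\|_{H^{1-s}} .$$
We sum over $j$.
\qeda

\end{document}
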